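\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\qpbar}{\overline{\mathbb{Q}}_p}
\newcommand{\zpbar}{\overline{\mathbb{Z}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Sel}{\operatorname{Sel}}
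\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Frob}{\operatorname{Frob}}
\renewcommand{\H}{\operatorname{H}}

\begin{document}

\title{Siegel eigensystems (mod $p$) and base change for torsion classes of $\GL_n(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

By work of Serre and Ghitza, the Hecke eigensystems of Siegel modular forms (mod $p$) can all be found on a definite group. Among them are Eisenstein systems made from torsion classes in the cohomology of congruence subgroups of $\GL_n(\Z)$. We show how to go back from such a system to a torsion class, and deduce that ordinary torsion classes with large Galois image admit base change to solvable totally real fields, under a genericity condition at $p$. The new class is found on the boundary of a Hilbert--Siegel variety.

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $n\geq 3$ and let $p>2n+1$ be a prime, with mod $p$ cyclotomic character $\omega$. For a totally real field $E$, Scholze~\cite{Sch} attaches a semisimple representation $G_E\to\GL_n(\fpbar)$ to each Hecke eigensystem in the mod $p$ cohomology of the locally symmetric spaces of $\GL_n/E$. We call these representations \emph{modular}. The eigensystem is not required to lift to characteristic zero. We prove the following.

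\begin{thm}\label{thm:main}
Let $\rho_0:G_\Q\to\GL_n(\fpbar)$ be attached to an eigensystem that is ordinary at $p$, in any degree and of any tame level. Let $F/\Q$ be a totally real solvable Galois extension of degree prime to $p$. Suppose that
\begin{enumerate}
\item[(i)] $\SL_n(k')\subset\rho_0(G_\Q)\subset\fpbar^\times\GL_n(k')$ for some finite field $k'$;
\item[(ii)] for $v\mid p$, no two one-dimensional Jordan--H\"older factors of $\rho_0|_{G_{F_v}}$ have ratio $1$ or $\omega$.
\end{enumerate}
Then $\rho_0|_{G_F}$ is modular.
\end{thm}

In characteristic zero, solvable base change is the theorem of Arthur and Clozel~\cite{AC}. Its proof by the trace formula does not see torsion. For torsion eigensystems the closest earlier result is that of Treumann and Venkatesh~\cite{TV}, who use Smith theory to treat cyclic extensions whose degree \emph{equals} $p$. Lipnowski~\cite{Lip} and Bergeron--Lipnowski~\cite{BL} use analytic torsion to study the size of the torsion under cyclic base change, but do not transfer eigenvalues. Theorem~\ref{thm:main} goes beyond these results already for $\GL_3$ and a real quadratic field. We do not treat non-ordinary classes, and we do not determine the level or the degree of the class over $F$.

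The starting point is the freedom displayed by Ghitza's theorems~\cite{Gh,Gh2}: modulo $p$, every Siegel eigensystem comes from an algebraic modular form, and also from a cusp form. A torsion class with representation $\rho$ gives the Siegel eigensystem $\rho\oplus1\oplus\rho^\vee$. This lifts to cusp forms, which do have a base change to $F$. The difficulty is to show that the resulting system over $F$ again comes from the boundary. If it did not, Taylor--Wiles patching would produce a Cohen--Macaulay module. Near a suitable reducible point the deformation space is the quotient of a vector space by $\mathbb{G}_m$, and the Galois action splits the module into modules of covariants, one for each weight of a spin representation. There are too many weights for all of these to be Cohen--Macaulay.

Several ideas are borrowed. The passage from the boundary to cusp forms of middle degree follows~\cite{Sch} and~\cite[\S5]{ACC}. The dimension count is that of Calegari--Geraghty~\cite{CG}, and the use of a one-dimensional prime goes back to Skinner--Wiles~\cite{SW}. The bounded range of Cohen--Macaulay modules of covariants was studied by Stanley~\cite{St} and Van den Bergh~\cite{VdB}. The expectation that cohomology has this shape comes from the conjectures surveyed in~\cite{EGH}. Our use of the congruence relation is modelled on Nekov\'a\v{r}~\cite{Nek}. We control Selmer groups by twisting, in the spirit of R\'edei symbols and of~\cite{MR}. We rely on Arthur's classification for $\Sp_{2n}$~\cite{Ar}, with whatever that work assumes, and on the vanishing theorem of Yang and Zhu~\cite{YZ}.

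Section~\ref{sect:prelim} collects the results we quote. Section~\ref{sect:spin} proves a statement of commutative algebra, whose proof can be postponed on a first reading. Section~\ref{sect:main} constructs a module to which that statement applies.

\section{Preliminaries}\label{sect:prelim}

We set $d=[F:\Q]$, which we may assume is at least $2$, and
\[
\delta=n(n+1)/2,\qquad a=\lfloor n/2\rfloor,\qquad b=\lceil n/2\rceil .
\]
The coefficient ring $\cO$ is the ring of integers of a large finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $k$. The cyclotomic character is $\epsilon$, and $E$ stands for either $\Q$ or $F$.

Let $\hat G=\SO_{2n+1}$. We embed $\GL_n$ in $\hat G$ by $g\mapsto g\oplus1\oplus g^\vee$, and write $\hat T$ for its diagonal torus and $Z=\mathbb{G}_m$ for its centre. The group $Z$ grades the matrix algebra and the Lie algebra $\fg=\bigoplus_{j=-2}^2\fg_j$ of $\hat G$. Here $\fg_0=\mathfrak{gl}_n$, $\fg_1$ is the standard representation, $\fg_2=\Lambda^2\fg_1$ and $\fg_{-j}=\fg_j^\vee$. An element of $\hat G$ is \emph{regular} if it has $2n+1$ distinct eigenvalues.

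Let $V$ be the tensor product of the spin representations of the factors of $\fg^d$. Its weights $\mu$ have multiplicity one, and each $2\mu$ is a character of $\hat T^d$. The formula
\[
P_g(X)=\prod_\mu\bigl(X-(2\mu)(g)\bigr)
\]
extends to a polynomial whose coefficients are regular class functions of $g\in\hat G^d$.

\subsection{Ordinary eigensystems}

Modularity of a representation is preserved by duality and by twisting with characters. By the Hochschild--Serre spectral sequence, allowing mod $p$ coefficient systems that become trivial at a deeper level gives no new modular representations.

Consider $\GL_n$ or $\Sp_{2n}$, with maximal torus $T$, and take the level at $p$ to be the pro-$p$ Iwahori subgroup. The dominant elements of $T(E\otimes\Q_p)$ act on cohomology with constant coefficients by Hecke operators. The \emph{ordinary part} is the summand on which they are invertible. It decomposes according to characters $\theta:T(E\otimes\Q_p)\to k^\times$. An eigensystem is \emph{ordinary} if it occurs in the ordinary part with coefficients in $k$.

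We need Hauseux's computation of derived ordinary parts~\cite[\S3]{Hau}; see \cite[\S5.3]{ACC} and \cite[\S2.3]{CN} for its formulation with complexes.

\begin{prop}\label{prop:bruhat}
Let $C$ be a bounded below complex of smooth $\cO/\varpi^s[\GL_n(\Q_p)]$-modules with admissible cohomology. The derived ordinary part of its induction from the Siegel parabolic to $\Sp_{2n}(\Q_p)$ has a filtration indexed by the subsets $I\subset\{1,\dots,n\}$. The piece indexed by $I$ is the derived ordinary part of $C$, with degrees raised by
\[
e(I)=\sum_{i\in I}i .
\]
The action of $T(\Q_p)$ on it is conjugated by a signed permutation with sign pattern $I$, and twisted by the unit part of an algebraic character.
\end{prop}

The filtration is by Bruhat cells, and $e(I)$ counts the roots of the Siegel radical that are positive for the corresponding Borel subgroup. For completed cohomology, taking derived $T(1+p\Z_p)$-invariants recovers the ordinary part at pro-$p$ Iwahori level.

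\subsection{Hilbert--Siegel varieties}

Let $X_K$ be the locally symmetric space of $\Sp_{2n}/E$ of neat level $K$, and $\partial X_K$ its Borel--Serre boundary. It is a geometric component, of dimension $[E:\Q]\delta$, of the Shimura variety of the group $G^*$ of symplectic similitudes with rational multiplier.

Let $\rho$ be a twist of $\rho_0$ and put $\bar r=\rho\oplus1\oplus\rho^\vee$. By (i), the three summands are irreducible and distinct over every solvable extension of $\Q$. Let $\fm$ be the maximal ideal of the unramified Hecke algebra of $\Sp_{2n}/E$ that corresponds to $\bar r|_{G_E}$.

\begin{lem}\label{lem:boundary}
Only the Siegel stratum contributes to $\H^*(\partial X_K,\cO)_\fm$. If $\rho|_{G_E}$ is not modular, then $\H^*(\partial X_K,\cO)_\fm=0$.
\end{lem}
\begin{proof}
The mod $p$ cohomology of a stratum is built from that of its Levi subgroup $\prod\GL_{n_i}\times\Sp_{2m}$, as in~\cite[\S3]{NT}. By~\cite{Sch} its eigensystems have representations $r'\oplus\bigoplus(\rho_i\oplus\rho_i^\vee)$, with $\rho_i$ modular and $r'$ self-dual of dimension $2m+1<2n+1$. For this to be $\bar r$ we need $m=0$ and a single $\rho_i$, equal to $\rho$ or $\rho^\vee$.
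\end{proof}

\begin{thm}[Yang--Zhu~\cite{YZ}]\label{thm:vanishing}
Suppose there is a prime $\ell\equiv1\pmod p$, split in $E$ and prime to the level, with $\bar r(\Frob_\ell)$ regular. Then $\H^i(X_K,k)_\fm=0$ for $i<[E:\Q]\delta$, and $\H^i_c(X_K,k)_\fm=0$ for $i>[E:\Q]\delta$.
\end{thm}

Their theorem applies to Shimura varieties of abelian type when $p$ exceeds the Coxeter number, here $2n$, and no root takes the value $\ell$ on the Satake parameter at a split prime $\ell$.

\begin{thm}[Congruence relation~\cite{Wed,DHKZ}]\label{thm:ES}
Let $\ell$ be an odd prime, split in $F$ and prime to the level. On the compactly supported $p$-adic cohomology of the Shimura variety of $G^*$ for $E=F$, geometric Frobenius at $\ell$ is a root of the Hecke polynomial. This is the characteristic polynomial of $\ell^{d\delta/2}$ times the Satake parameter, in the tensor product of the $d$ spin representations.
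\end{thm}

\subsection{Cusp forms and their Galois representations}\label{sect:cusp}

Suppose that $\H^*(\partial X_K,\cO)_\fm[1/p]=0$. Then $\H^*(X_K,\cO)_\fm\otimes\qpbar$ comes from discrete automorphic representations $\pi$. No two constituents of $\bar r$ differ by a cyclotomic twist, so the Arthur parameter of such a $\pi$ is trivial on $\SL_2$. It is therefore a self-dual cuspidal $\Pi_{2n+1}$, or of the form $\Pi_{2n}\boxplus1$. In particular $\pi$ is cuspidal and $\pi_\infty$ is in the discrete series~\cite{Ar}.

There is an associated representation $r_\pi$ of $G_E$. It matches the local parameters of $\pi$ up to semisimplification at every finite place (\cite[Theorem 2.1.1]{BLGGT} and~\cite{Car}). It is orthogonal~\cite{BC2}, and complex conjugations have trace $\pm1$~\cite{CLH}. After conjugation over $\qpbar$ we may assume that $r_\pi:G_E\to\hat G(\zpbar)$ lifts $\bar r$.

Suppose $\pi_v$, for $v\mid p$, has an ordinary eigenvector with tame character $(\theta_1,\dots,\theta_n)$. Then it is a subquotient of a principal series whose slopes are the Hodge--Tate weights. By weak admissibility, $r_\pi|_{G_{E_v}}$ is upper triangular with diagonal
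\begin{equation}\label{eq:ord}
\epsilon^n\theta_n,\ \dots,\ \epsilon\theta_1,\ 1,\ (\epsilon\theta_1)^{-1},\ \dots,\ (\epsilon^n\theta_n)^{-1}.
\end{equation}

We also use Rodier's criterion: a principal series induced from a character with trivial stabilizer in the Weyl group is irreducible, unless that character composed with some coroot is $|\cdot|$.

\section{Modules satisfying the spin relation}\label{sect:spin}

Let $\kappa$ be an algebraically closed field of characteristic zero. Let $x_1,\dots,x_D$ be variables with weights in $\{\pm1,\pm2\}$. We assume:
\begin{enumerate}
\item[(A1)] At least two weights are positive, at least two are negative, and their absolute values add up to $dn$. If $n$ is even, all weights are even. If $n$ is odd, at least two weights are odd, and for some sign $s$ both $2s$ and $-s$ occur.
\end{enumerate}
Let $B^{(j)}\subset\kappa[[x]]$ consist of the series of weight $j$, and put $B=\bigoplus B^{(j)}$ and $A=B^{(0)}$. Then $A$ is a complete normal local domain of dimension $D-1$, and each $B^{(j)}$ is finite over $A$.

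An element of $\hat G(B)$ is \emph{homogeneous} if its matrix entries of degree $j$ lie in $B^{(j)}$. Let $\Gamma$ be a group, and $r=(r_\tau):\Gamma\to\hat G(B)^d$ a homomorphism with homogeneous values. Modulo $(x)^2$ we can write
\[
r_\tau=\Bigl(1+\sum_i x_ic_{\tau,i}\Bigr)\rho_\tau,
\]
where $\rho_\tau:\Gamma\to\GL_n(\kappa)$, and $c_{\tau,i}$ is a cocycle with values in $\fg_j$ when $x_i$ has weight $j$. We assume:
\begin{enumerate}
\item[(A2)] Each $\ad^0\rho_\tau$ is irreducible. For each $\tau$ and $j$, the classes of the $c_{\tau,i}$ with $x_i$ of weight $j$ are linearly independent in $\H^1(\Gamma,\fg_j)$.
\item[(A3)] For some $\gamma_0\in\Gamma$, the $nd$ eigenvalues of the matrices $\rho_\tau(\gamma_0)$ are multiplicatively independent.
\end{enumerate}

Put $G_0=\SO_{2n+1}^d$ if $n$ is odd, and $G_0=\SO_{2n}^d$ if $n$ is even. By (A1), $r$ takes values in $G_0$. For odd $n$ the $\Lie G_0$-module $V$ is irreducible, and we call it \emph{wide}. For even $n$ its constituents are the tensor products of $d$ half-spin representations $S^+=\Lambda^{\rm even}\fg_1$ or $S^-=\Lambda^{\rm odd}\fg_1$. We call such a constituent \emph{wide} if $S^-$ occurs in it at most once.

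\begin{thm}\label{thm:window}
Let $M$ be a maximal Cohen--Macaulay $A$-module with an $A$-linear action of $\Gamma$, such that
\begin{equation}\label{eq:spin}
P_{r(\gamma)}(\gamma^2)=0\quad\text{on $M$, for all }\gamma\in\Gamma.
\end{equation}
Let $\Omega$ be an algebraic closure of the fraction field of $B$. Put $H=M\otimes_A\Omega$, and let $\cG$ be the identity component of the Zariski closure of $\Gamma$ in $G_0\times\GL(H)$ over $\Omega$. Then a Levi subgroup $L$ of $\cG$ maps isogenously onto $G_0$. Every irreducible constituent of $H$ under $\Lie L$ is a constituent of $V$, and none of them is wide.

In particular, $M=0$ if $n$ is odd.
\end{thm}

\subsection{Root operators}

The matrices $\rho_\tau(\gamma_0)$ are regular in $\hat G$. After conjugation by homogeneous elements, which preserves (A2), we may therefore assume $r(\gamma_0)\in\hat T(A)^d$. The roots of $P_{r(\gamma_0)}$ are distinct modulo the maximal ideal of $A$. Hence $M=\bigoplus_\mu M_\mu$, where $\gamma_0^2$ acts on $M_\mu$ by $(2\mu)(r(\gamma_0))$. By (A3), the Zariski closure of the group generated by $\gamma_0^2$ is a torus $\tilde T\subset\cG$ isogenous to $\hat T^d$. Its Lie algebra acts on $M_\mu$ through $\mu$.

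Let $\fh\subset\Lie\cG$ be the Lie algebra over $A$ generated by the $\Gamma$-conjugates of the rational points of $\Lie\tilde T$. It preserves $M\subset H$, and it is the sum of its weight spaces under $\tilde T$. Fix a Chevalley basis $(E_\beta)$ of $\Lie G_0$, and write $|\beta|$ for the weight of $\beta$ under the diagonal copy of $Z$. The projection of $\fh_\beta$ to $\Lie G_0$ is $\fb_\beta E_\beta$, for an $A$-submodule $\fb_\beta\subset B^{(|\beta|)}$.

\begin{lem}\label{lem:roots}
For every root $\beta$ of $G_0$ we have $\fb_\beta=B^{(|\beta|)}$.
\end{lem}
\begin{proof}
Modulo $(x)$, the projection of $\fh$ is a $\Gamma$-stable subspace of $\mathfrak{gl}_n^d$ containing the diagonal matrices. By (A2) it is everything. This settles the case $|\beta|=0$. Taking brackets, we see that $\fb_\beta$ depends only on $|\beta|$ and on the factor $\tau$ containing $\beta$. Fix $\tau$ and write $\fb_j$ accordingly.

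If $h$ is the standard generator of $\Lie Z$ in that factor, then
\[
\operatorname{Ad}(r(\gamma))h\equiv h-\sum_i \operatorname{wt}(x_i)\,x_i\,c_{\tau,i}(\gamma)\pmod{(x)^2}.
\]
By (A2), $\fb_j$ contains an element $x_i'\equiv x_i\pmod{(x)^2}$ for each $x_i$ of weight $j$. The $x_i'$ form a new system of homogeneous coordinates.

The $A$-module $B^{(j)}$ is generated by the monomials in the $x_i'$ of weight $j$ that have no nontrivial factor of weight zero. For $j=\pm1,\pm2$ these are single variables, or products of two variables of weights $\pm(1,1)$ or $\pm(2,-1)$. The products lie in $\fb_j$, because $[\fg_{j_1},\fg_{j_2}]=\fg_{j_1+j_2}$ for these pairs.
\end{proof}

The lemma shows that $\cG$ surjects onto $G_0$. Let $U$ be the kernel. Relation~\eqref{eq:spin} is Zariski closed, so it holds on $\cG$. In particular $u^2$ is unipotent for all $u\in U$, and $U^\circ$ is the unipotent radical of $\cG$. Choose a Levi subgroup $L\supset\tilde T$. It maps isogenously onto $G_0$. The weights of $H$ are weights of $V$, which is a sum of minuscule representations of $\Lie G_0$. Thus every constituent of $H$ is a constituent of $V$.

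Suppose $u\in U$ centralizes $\tilde T$. Take $s\in\tilde T$ with $P_s$ separable. Then $(us)^2$ is killed by $P_s$, so $u^2$ is semisimple, and hence $u^2=1$. Therefore $\Lie U$ has no zero weight. As it is an $L$-module, it has no weight in the root lattice. So $\fh_\beta\subset\Lie L$ for every root $\beta$. Identifying $\Lie L$ with $\Lie G_0$, we conclude that
\begin{equation}\label{eq:preserve}
B^{(|\beta|)}E_\beta\,M\subset M\quad\text{for every root $\beta$ of $G_0$.}
\end{equation}

\subsection{Two Koszul complexes}

Suppose a wide constituent $V_0$ occurs in $H$, with isotypic part $V_0\otimes H_0$. Distinct constituents of $V$ have disjoint sets of weights. Choose a rational weight basis $(v_\mu)$ of $V_0$. Then $M_\mu=v_\mu\otimes N_\mu$ for nonzero maximal Cohen--Macaulay modules $N_\mu\subset H_0$. By~\eqref{eq:preserve},
\begin{equation}\label{eq:shift}
B^{(|\beta|)}N_\mu\subset N_{\mu+\beta}\quad\text{whenever $\mu$ and $\mu+\beta$ are weights of $V_0$.}
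\end{equation}

Put $c=1$ if $n$ is odd and $c=2$ if $n$ is even. The ideal $B^{(c)}B^{(-c)}$ of $A$ has height at least two. Indeed, for even $n$ it vanishes only at the closed point, and for odd $n$ only where all the odd variables vanish.

Choose a weight $\mu_0$ of $V_0$ with $|\mu_0|$ minimal. For $w\in c\Z$ let $N^{(w)}$ be the reflexive hull of $B^{(w)}N_{\mu_0}$. Then $N=\bigoplus N^{(w)}$ is a graded $B$-module. At a height one prime of $A$, the ring $B$ has a unit of weight $c$, so the inclusions~\eqref{eq:shift} become equalities. Since $N_\mu$ is reflexive, it follows that $N_\mu=N^{(|\mu|-|\mu_0|)}$. Because $V_0$ is wide, $|\mu|-|\mu_0|$ takes every value in
\[
\mathcal{W}=\{0,c,2c,\dots,dn-c\}.
\]
So $N^{(w)}$ is maximal Cohen--Macaulay for $w\in\mathcal{W}$. On the punctured spectrum of $A$, its module of sections is $N^{(w)}$, and its $\H^i$ vanishes for $0<i<D-2$.

Suppose there are $D_+$ positive variables, of total weight $w_+$. They generate an ideal of $B$ containing the maximal ideal of $A$. Hence each graded piece of their Koszul complex on $N$ is exact on the punctured spectrum. If $w\in\mathcal{W}$ and $w\geq w_+$, the piece of weight $w$ involves only weights in $\mathcal{W}$. Since $D_+-1<D-2$, the vanishing above shows that its last map is surjective on sections:
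\[
N^{(w)}=\sum_{\operatorname{wt}(x_i)>0}x_iN^{(w-\operatorname{wt}(x_i))}.
\]
The negative variables have total weight $w_+-dn$. The same argument gives the corresponding equality with negative variables for $0\leq w\leq w_+-c$.

These two ranges cover $\mathcal{W}$, and the right-hand sides involve only weights in $\mathcal{W}$. We may therefore iterate. A monomial of bounded weight and large degree has a nontrivial factor of weight zero. So $N^{(w)}=\fm_AN^{(w)}$ for $w\in\mathcal{W}$, and $N^{(0)}=0$ by Nakayama's lemma. This contradiction proves Theorem~\ref{thm:window}.\qed

\section{Restriction to the boundary}\label{sect:main}

Throughout this section we assume that $\rho_0|_{G_F}$ is \emph{not} modular.

By Lemma~\ref{lem:boundary}, the boundary cohomology over $F$ vanishes at $\fm$. Over $\Q$ it vanishes after inverting $p$. Otherwise $\rho_0$, being irreducible, would come from a cohomological cusp form on $\GL_n$, and~\cite{AC} would make $\rho_0|_{G_F}$ modular. Thus \S\ref{sect:cusp} applies over both fields.

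\subsection{Congruences with cusp forms}

After a quadratic twist unramified at $p$, the given eigensystem occurs in the ordinary cohomology of
\[
Y=\GL_n(\Q)\backslash\GL_n(\mathbb{A})/K_Y\operatorname{O}(n)\mathbb{R}_{>0}.
\]
We may take $K_Y$ to be a neat principal congruence subgroup away from $p$. Let $S_0$ consist of $p$ and the primes that divide the level or ramify in $F$.

Choose a prime $\ell_0\geq5$ not dividing $p(p-1)d$, the order of $\rho_0(G_\Q)$, or the order of any character of $T(\Q_p)$ in the ordinary cohomology of $Y$. By Chebotarev's theorem there is a Dirichlet character $\chi_0$ of order $\ell_0$ and prime conductor $\ell_1\notin S_0$ with $\chi_0(\ell)\neq1$ for all $\ell\in S_0$. Put $S=S_0\cup\{\ell_1\}$. We twist the eigensystem by $\chi_0$, and let $\rho$ be the twist of $\rho_0\chi_0$ by a power of $\omega$ for which the boundary eigensystem is $\bar r=\rho\oplus1\oplus\rho^\vee$. These choices have three consequences.
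\begin{itemize}
\item For $j\neq0$ and $v$ above $S$, no Jordan--H\"older factor of $\fg_j|_{G_{F_v}}$ is $1$ or $\omega$.
\item There is an element $\sigma_0\in G_F$ of an inertia group at $\ell_1$ that generates a pro-$\ell_0$ group, with $\bar r(\sigma_0)\in Z(k)$ of order $\ell_0$.
\item If $\rho_0(\sigma)$ has distinct eigenvalues and $\chi_0(\sigma)\neq1$, then $\bar r(\sigma)$ is regular. In particular Theorem~\ref{thm:vanishing} applies.
\end{itemize}

Put $h=\binom a2+\binom b2$. For $I\subset\{1,\dots,n\}$ with complement $I^c$, define
\[
d_1(I)=|I|-a,\qquad d_2(I)=e(I)-|I|-h,\qquad d_{-j}(I)=d_j(I^c).
\]
Then
\begin{equation}\label{eq:sums}
d_1+d_{-1}=n-2a,\qquad d_2+d_{-2}=a.
\end{equation}
We call $I$ \emph{one-sided} if $d_1,d_2\leq0$ or $d_{-1},d_{-2}\leq0$. We call $I$ \emph{balanced} if all $d_j\geq0$, and $d_1+d_2\geq1$ and $d_{-1}+d_{-2}\geq1$. Both notions are stable under $I\mapsto I^c$.

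\begin{lem}\label{lem:subset}
Every integer $e\in[0,\delta]$ equals $e(I)$ for some $I$ that is one-sided or balanced.
\end{lem}
\begin{proof}
If $e(I)=e$, then $d_1+d_2=s:=e-a-h$ and $d_{-1}+d_{-2}=b-s$. The subsets of size $a$ realize all sums from $\binom{a+1}2$ to $\binom{a+1}2+ab$. We have $e=\binom{a+1}2+\binom b2+s$, and $\binom b2+b-1\leq ab$ because $b\geq2$.

So if $s\leq b-1$ and $e\geq\binom{a+1}2$, we can take $|I|=a$. Then $d_1=0$, $d_2=s$ and $d_{-2}=a-s$. This set is one-sided if $s\leq0$ and balanced otherwise. If $e<\binom{a+1}2$, take $I\subset\{1,\dots,a\}$, for which $d_1,d_2\leq0$. If $s\geq b$, pass to complements.
\end{proof}

For a place $v\nmid p$, let $\Delta_v$ be the maximal $p$-power quotient of $T(k_v)$. Let $K_1(v)$ be the kernel of the map from the Iwahori subgroup of $\Sp_{2n}(E_v)$ to $\Delta_v$.

\begin{prop}\label{prop:forward}
There are a level $K_S$, pro-$p$ Iwahori at $p$, and a character $\theta$ of $T(\Q_p)$ with the following properties.
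\begin{enumerate}
\item[(a)] Let $Q$ be a finite set of primes outside $S$. Let $\chi:G_\Q\to1+t\,k[t]/t^N$ be a character unramified outside $Q$. Let $\mathbb{T}$ be the unramified Hecke algebra acting on $\H^\delta(X_K,\cO)_{\fm,\theta}$, where $K$ is $K_S$ at $S$, is $K_1(q)$ at $q\in Q$, and is hyperspecial elsewhere. Then $\mathbb{T}$ is $\cO$-flat and reduced, and the eigensystem of
\[
r_\chi=\rho\chi\oplus1\oplus(\rho\chi)^\vee
\]
defines a homomorphism $\mathbb{T}\to k[t]/t^N$.
\item[(b)] The representation $\bar r|_{G_{\Q_p}}$ is upper triangular with diagonal~\eqref{eq:ord}. The set $I$ of those $i$ for which $\omega^i\theta_i$ occurs in $\rho$ is one-sided or balanced.
\end{enumerate}
\end{prop}
\begin{proof}
Fix a character $\theta_Y$ of $T(\Q_p)$ occurring in the ordinary cohomology of $Y$ at our eigensystem. Let $i_0$ be the highest degree in which it occurs with coefficients in $k$. Since $\dim Y=\delta-1$, Lemma~\ref{lem:subset} gives a set $I$ with $e(I)=\delta-i_0$. Let $\theta$ be the character that Proposition~\ref{prop:bruhat} associates with $I$ and $\theta_Y\cdot(\chi_0\circ\det)$.

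Choose $K_S$ with an Iwahori decomposition, so that its Levi part is the kernel of $\chi_0\circ\det$ on $K_{Y,S}$. Let $C$ be the maximal $p$-quotient of $\prod_{q\in Q}(\Z/q)^\times$. At $Q$ we first use the kernel of the determinant map from the Siegel parahoric to $C$. This gives a level $K'\supset K$.

Theorem~\ref{thm:vanishing} shows that $\H^\delta(X_{K'},\cO)_\fm$ is torsion-free and surjects onto $\H^\delta(\partial X_{K'},\cO)_\fm$. At infinite level at $p$, the cohomology of the Siegel stratum is a sum, over cusps, of inductions of the completed cohomology of $\GL_n$. Consider the summand given by the identity cusp and by the localization at our twisted eigensystem for $\GL_n$. The Levi space at this cusp is a trivial cover of $Y$, because $\chi_0$ and the characters of $C$ are global. Passing to the cover therefore just twists the Hecke action by $\chi_0$ and by the universal character of $C$.

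Apply Proposition~\ref{prop:bruhat} to this summand and take the $\theta$-part. The $\ell_0$-primary part of a character in the piece indexed by $I'$ determines $I'$, since $\chi_0(p)\neq\chi_0(p)^{-1}$. So only the piece indexed by $I$ survives. Passing to pro-$p$ Iwahori level and to the limit over $s$, we obtain a direct summand of $R\Gamma(\partial X_{K'},\cO)_{\fm,\theta}$. Its cohomology modulo $\varpi$ in degree $i$ is the localization of
\[
\H^{i-e(I)}(Y,k)_{\theta_Y}\otimes k[C].
\]
The top degree is $\delta$, so in that degree this module is a quotient of the integral cohomology. It contains a free $k[C]$-module of rank one with the eigensystem of the universal twist of $\rho$. Specializing to $\chi$ gives the homomorphism at level $K'$.

At both levels the cohomology is torsion-free, and by \S\ref{sect:cusp} it is semisimple after inverting $p$. So the Hecke algebra of level $K$ is flat and reduced, and surjects onto that of level $K'$. This proves (a).

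In particular some cusp form $\pi$ contributes. Reducing~\eqref{eq:ord} gives the first claim of (b). The $\ell_0$-primary parts of the $\theta_i$ show that the set in (b) is $I$ or $I^c$.
\end{proof}

From now on $I$ is the set in (b), and $d_j=d_j(I)$. By (ii) and the choice of $\chi_0$, the diagonal characters of $\bar r|_{G_{F_v}}$ are distinct for $v\mid p$, and no root takes the value $\omega$ on them. The flag in (b) is therefore stable under $Z$. Let $\fg_j^+$ be the intersection of $\fg_j$ with the nilradical of its stabilizer. Then $\dim\fg_1^+=|I|$ and $\dim\fg_2^+=\sum_{i\in I}(i-1)$.

A complex conjugation $c_\infty$ has trace $\pm1$ on $r_\pi$, so its fixed space in $\rho$ has dimension $a$. Hence
\begin{equation}\label{eq:euler}
d_j=\dim\fg_j^+-\dim\fg_j^{c_\infty}\qquad(j=\pm1,\pm2).
\end{equation}

\subsection{Selmer groups}

For $j\neq0$, let $\Sel(F,\fg_j)$ consist of the classes that are unramified outside $S$ and come from $\H^1(F_v,\fg_j^+)$ at each $v\mid p$. We use the same notation for twists. At a place of norm $1$ modulo $p$ with regular Frobenius, $\fg_j$ has no local cohomology. Allowing ramification at such a place therefore changes nothing.

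\begin{prop}\label{prop:selmer}
After enlarging $k$, we can find for each $N\geq2$ a set $Q_N^0$ of primes outside $S$, of size independent of $N$, and a character $\chi_N:G_\Q\to1+t\,k[t]/t^N$ unramified outside $Q^0_N$, such that:
\begin{enumerate}
\item[(a)] each $q\in Q_N^0$ splits in $F(\mu_{p^N})$, and $\bar r(\Frob_q)$ is regular;
\item[(b)] $\chi_N\bmod t^2$ is trivial on the decomposition groups at $S$;
\item[(c)] for $j\neq0$, the image of $\Sel(F,\fg_j\otimes(\chi_N^j\bmod t^2))$ in $\Sel(F,\fg_j)$ has dimension at most $d\max(d_j,0)$.
\end{enumerate}
\end{prop}
\begin{proof}
Since $p\nmid d$, Shapiro's lemma reduces us to the Selmer groups $\Sel(W)$ over $\Q$ of the irreducible modules $W=\fg_j\otimes\xi$. Here $\xi$ runs over the irreducible representations of $\Gal(F/\Q)$. Let $\Sel^\perp\subset\H^1(\Q,W^\vee(1))$ be the dual Selmer group. By~\eqref{eq:euler} and the Greenberg--Wiles formula,
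\begin{equation}\label{eq:GW}
\dim\Sel(W)-\dim\Sel^\perp=d_j\dim\xi .
\end{equation}

For $u\in\Sel(W)$ and $v\in\Sel^\perp$, the class $u\cup v\in\H^2(\Z[1/S],k(1))$ is locally trivial, hence zero. Choose cocycles representing bases, and cochains $f=f_{u,v}$, bilinear in $(u,v)$, with $df=u\cup v$. Let $L_0=F(\mu_{p^\infty},\ell^{1/p}:\ell\in S)$. The element $\sigma_0$ fixes $L_0$, so there are $\sigma\in G_{L_0}$ with $\bar r(\sigma)$ regular. For these we define the bilinear form
\[
\Phi_\sigma(u,v)=f(\sigma)+\bigl\langle u(\sigma),\sigma(\sigma-1)^{-1}v(\sigma)\bigr\rangle .
\]

We claim that the $\Phi_\sigma$ span all bilinear forms. Let $L_1/L_0$ be cut out by $\bar r$. For $g,g'\in G_{L_1}$, a direct computation gives
\begin{equation}\label{eq:comm}
\Phi_{[g,g']\sigma}(u,v)-\Phi_\sigma(u,v)=\langle u(g'),v(g)\rangle-\langle u(g),v(g')\rangle .
\end{equation}
The element $\sigma_0$ is central in $\Gal(L_1/\Q)$, and acts on $W$ and $W^\vee(1)$ by distinct nontrivial scalars. So these modules are not isomorphic, and restriction to $G_{L_1}$ is injective on their $\H^1$. If $(u_i)$ and $(v_l)$ are bases of the two Selmer groups, Schur's lemma now shows that the vectors $((u_i(g))_i,(v_l(g))_l)$, for $g\in G_{L_1}$, span $\bigoplus_iW\oplus\bigoplus_lW^\vee(1)$. The right side of~\eqref{eq:comm} is bilinear in these vectors, and the claim follows.

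After enlarging $k$, we can thus find finitely many $\sigma_i$ and scalars $\lambda_i$ such that $\Phi=\sum\lambda_i\Phi_{\sigma_i}$ has maximal rank for every $W$. Choose distinct primes $q_i$ whose Frobenius elements agree with $\sigma_i$ on $F(\mu_{p^N},\ell^{1/p}:\ell\in S)$ and on a finite Galois extension through which $\bar r$ and all our cochains factor. Let $Q_N^0=\{q_i\}$.

Let $\psi=\sum\psi_i$, where $\psi_i:(\Z/q_i)^\times\to k$ are homomorphisms to be chosen. Each $\ell\in S$ is a $p$-th power modulo $q_i$, so $\psi$ is trivial at $S$. Suppose $u$ lifts to a Selmer class $u+tu'$ for $W\otimes(1+tj\psi)$. Then $du'=-j\psi\cup u$, so
\[
u'\cup v-j\psi\cup f
\]
is a $2$-cocycle with values in $k(1)$. Its invariants at $S$ vanish, by the orthogonality of the local conditions.

At $q_i$ we have $v=dy$ with $y=(\sigma_i-1)^{-1}v(\sigma_i)$, and the cocycle is cohomologous to $-j\psi\cup(f+u\cup y)$. Here $f+u\cup y$ is the unramified homomorphism whose value at Frobenius is $\Phi_{\sigma_i}(u,v)$. The invariant at $q_i$ is therefore $j\Phi_{\sigma_i}(u,v)$ times a scalar that depends only on $\psi_i$ and can take any value. Choose $\psi_i$ so that this scalar is $\lambda_i$.

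Since the invariants add up to zero, $\Phi(u,v)=0$ for all $v$. By~\eqref{eq:GW}, the liftable classes span a space of dimension at most $\max(d_j,0)\dim\xi$. Finally, $1+t\psi$ lifts to a character $\chi_N$ modulo $t^N$, because $q_i\equiv1\pmod{p^N}$.
\end{proof}

\subsection{Patching}

We now work over $F$ and put $D=db$. For each $N$ we choose a set $Q_N$ of places of $F$, all of norm $1$ modulo $p^N$ and with regular Frobenius. It consists of:
\begin{enumerate}
\item the places above $Q_N^0$;
\item Taylor--Wiles places that kill the dual Selmer group of $\ad\rho$;
\item $D$ families $(v_\tau)_{\tau\in\Gal(F/\Q)}$ of places lying over distinct rational primes that split in $F$ and have no other divisor in $Q_N$.
\end{enumerate}
Places of the second kind exist by (i) and the usual argument (\cite[\S2.5]{CHT}, \cite[\S6.2]{ACC}). Their Frobenius can be made regular in $\hat G$ by means of $\sigma_0$. We may take $m=|Q_N|$ independent of $N$.

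\subsubsection{The modules}

Let $\Delta_N=\prod_{v\in Q_N}\Delta_v$. Let $K_N$ be $K_1(v)$ at $v\in Q_N$, pro-$p$ Iwahori at $p$, a fixed small level at the other places above $S$, and hyperspecial elsewhere. We write $\theta$ also for its composite with the norm, and put
\[
M_N=\H^{d\delta}(X_{K_N},\cO)_{\fm,\theta}.
\]
Let $\mathbb{T}_N$ be the unramified Hecke algebra of $M_N$.

\begin{lem}\label{lem:free}
The module $M_N$ is free over $\cO[\Delta_N]$, of nonzero rank independent of $N$. The eigensystem of $r_{\chi_N}|_{G_F}$ defines a homomorphism $\mathbb{T}_N\to k[t]/t^N$.
\end{lem}
\begin{proof}
The boundary cohomology vanishes, so by Theorem~\ref{thm:vanishing} the localized mod $\varpi$ cohomology is concentrated in one degree, at every level. This gives freeness.

For $v\in Q_N$, every lift of $\bar r|_{G_{F_v}}$ is a sum of characters. So for any contributing $\pi$, the representation $\pi_v$ is an irreducible principal series. If it has Iwahori-fixed vectors, it is unramified and has $2^nn!$ independent ones. The rank is therefore $(2^nn!)^m$ times the rank with no auxiliary level.

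Let $\pi$ over $\Q$ contribute to the module of Proposition~\ref{prop:forward}(a) for $Q=Q_N^0$. By~\cite{AC} its parameter has a base change to $F$. Regularity at infinity shows that this is again a sum of distinct self-dual cuspidal representations of orthogonal type. By~\cite{Ar}, the generic member $\pi_F$ of the corresponding packet is automorphic. It is in the discrete series at infinity, and so it is cuspidal and contributes to the cohomology in degree $d\delta$.

At $v\mid p$, Rodier's criterion shows that $\pi_{F,v}$ is a full principal series, since no root takes the value $\omega$ on~\eqref{eq:ord}. So it has an ordinary vector with character lifting $\theta$. At $v\in Q_N$ it is a principal series with $K_1(v)$-fixed vectors. At the other places above $S$, the restrictions of the parameters to inertia lie in a finite set independent of $N$. The $\pi_{F,v}$ thus lie in finitely many Bernstein components, and one level serves for all $N$.

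Hence $\mathbb{T}_N$ maps to the algebra $\mathbb{T}$ of Proposition~\ref{prop:forward}, compatibly with restriction of Galois representations. This gives the homomorphism and shows that $M_N\neq0$.
\end{proof}

Fix lifts of the $\tau\in\Gal(F/\Q)$ to $G_\Q$. For a representation $r$ of $G_F$, put $r_\tau(\gamma)=r(\tau\gamma\tau^{-1})$.

\begin{lem}\label{lem:relation}
There is a multiple $N_0$ of $p$, independent of $N$ and divisible only by primes in $S$, such that $G_{F(\mu_{N_0})}$ acts on $M_N$, commuting with $\mathbb{T}_N$ and $\Delta_N$. After twisting this action by $\epsilon^{d\delta/2}$, we have $P_{(r_{\pi,\tau}(\gamma))_\tau}(\gamma^2)=0$ on the contribution of each $\pi$.
\end{lem}
\begin{proof}
Extend $K_N$ to a level for $G^*$. At $S$ let it contain the principal congruence subgroup of some fixed level $N_0$. At $v\in Q_N$ impose the condition defining $K_1(v)$ on the adjoint torus. Since $p$ is odd, at the primes below $Q_N$ this level contains the scalar units and has surjective multiplier. So the component $X_{K_N}$ and its Hecke correspondences are defined over $\Q(\mu_{N_0})$. Moreover, for $\ell\equiv1\pmod{N_0}$ prime to the level, the central Hecke operator at $\ell$ acts trivially.

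For such an $\ell$ that splits in $F$, the squares of the roots of the Hecke polynomial are $\ell^{d\delta}$ times the values of the $2\mu$ on $(r_{\pi,\tau}(\Frob_\ell))_\tau$. Now apply Theorem~\ref{thm:ES} and Chebotarev's theorem. The square root of $\epsilon$ makes sense because $\epsilon$ takes values in $1+p\Z_p$.
\end{proof}

\subsubsection{The deformation rings}

Consider the lifts $r$ of $\bar r|_{G_F}$ to $\hat G$ such that:
\begin{itemize}
\item $r$ is unramified outside $S$ and $Q_N$;
\item $r(\sigma_0)$ is the Teichm\"uller lift of $\bar r(\sigma_0)$ in $Z$;
\item at $v\mid p$, $r$ preserves a lift of our flag, and its diagonal characters agree on inertia with~\eqref{eq:ord}, taken with the Teichm\"uller lift of $\theta$.
\end{itemize}
Let $R_N$ classify them up to conjugation by elements of $\SL_n$ that reduce to the identity. This group acts freely, because $\rho$ is irreducible and $p\nmid n$.

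Conjugation by $Z$ makes $R_N$ a complete graded ring, and we choose the universal lift to be homogeneous. The quotient of $R_N$ by its elements of nonzero weight is the ordinary deformation ring of $\rho|_{G_F}$, with fixed characters on inertia.

\begin{lem}
The subring $R_N^{(0)}$ is topologically generated by traces. Consequently it surjects onto $\mathbb{T}_N$.
\end{lem}
\begin{proof}
Let $R'$ be the closed subalgebra generated by the traces. We apply~\cite[Theorem 1.4.4]{BC} with the three idempotents given by $\sigma_0$. After conjugation in $\SL_n(R_N^{(0)})$, the $R'$-algebra generated by the universal lift is a generalized matrix algebra. Its entries lie in modules $\cA_{ij}$, for $i,j\in\{1,0,-1\}$, with $\cA_{ii}=R'$ and $\cA_{ij}\cA_{jl}\subset\cA_{il}$.

Orthogonality gives $\cA_{ij}=\cA_{-j,-i}$, so we may write this module as $\cA_{i-j}$. These modules generate $R_N$. A product of them of weight zero factors into terms $\cA_1\cA_{-1}$, $\cA_2\cA_{-2}$ and $\cA_{\pm1}^2\cA_{\mp2}$, all of which lie in $R'$. This proves the first claim.

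The second follows because $\mathbb{T}_N$ is flat and reduced, and each $r_\pi$ defines a point of $R_N$.
\end{proof}

\subsubsection{Passage to the limit}

The rings $R_N$ are graded quotients of one power series ring in homogeneous variables. We patch in the usual way, by taking the ultraproducts of finite quotients and then their inverse limit. This gives a complete graded ring $R$ and a finite $R^{(0)}$-module $M_\infty$. The ultrapower $\Gamma_F$ of $G_F$ has a homogeneous representation $r$ over $R$. The ultrapower $\Gamma$ of $G_{F(\mu_{N_0})}$ acts on $M_\infty$. By Lemma~\ref{lem:relation}, relation~\eqref{eq:spin} holds for $(r_\tau)_\tau$.

Let $\mathcal{I}$ be the ideal of $\bigoplus R^{(j)}$ generated by the elements of nonzero weight, and put $J=\mathcal{I}\cap R^{(0)}$.

\begin{prop}\label{prop:patched}
\begin{enumerate}
\item[(a)] The module $M_\infty$ is finite free over $S_\infty=\cO[[\Z_p^{nm}]]$. It is Cohen--Macaulay over $R^{(0)}$, of dimension $1+nm$.
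\item[(b)] We have $\dim R^{(0)}/J\leq1+nm-(D-1)$. At a prime of this dimension, the local ring of $R^{(0)}/J$ is a field of characteristic zero.
\item[(c)] There is a prime $\fq\supset J$ in the support of $M_\infty$ such that $\mathcal{I}_\fq$ has a set of generators with $d\max(d_j,0)$ elements of weight $j$, for $j=\pm1,\pm2$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) Freeness follows from Lemma~\ref{lem:free}. The Weyl invariants of $S_\infty$ form a power series ring, over which $S_\infty$ is finite free. They act through $R^{(0)}$, by means of the characteristic polynomials of generators of tame inertia at $Q_N$. This gives the second claim.

(b) This is the Taylor--Wiles--Kisin presentation for $\GL_n$. Let $s$ be the number of places above $S$. The local lifting rings away from $p$ are reduced, flat and equidimensional of relative dimension $n^2$~\cite[Theorem 2.5]{Sho}. By (ii), the ordinary lifting ring at $v\mid p$ is formally smooth of relative dimension $n^2+[F_v:\Q_p]\binom n2$.

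After adding $n^2s-1$ framing variables, $R^{(0)}/J$ is a quotient of a power series ring in $nm-d(a^2+b^2)$ variables over the completed tensor product of these rings. That power series ring is reduced, flat and equidimensional. The claim follows from $a^2+b^2-\binom n2=b$.

(c) The representations $r_{\chi_N}$ give maps $z_N:R_N\to k[t]/t^N$, with limit $z:R\to k[[t]]$. Let $\fq$ be the kernel of $z$ on $R^{(0)}$. It contains $J$.

Let $\mathfrak{a}$ be the maximal ideal of the ring of Weyl invariants of $S_\infty$. Suppose $f\in R^{(0)}$ kills $M_\infty$, and lift $f$ to the common power series ring. For each $i$ we have $fM_N\subset\mathfrak{a}^iM_N$ for all $N$ in a set of the ultrafilter. The modules $M_N$ have a bounded number $l$ of generators over $\mathbb{T}_N$, so $f^l\in\mathfrak{a}^i\mathbb{T}_N$ by the Cayley--Hamilton theorem. By Lemma~\ref{lem:free}, the restriction of $z_N$ to $R_N^{(0)}$ factors through $\mathbb{T}_N$. Hence $t^i\mid z(f)^l$ for every $i$. So $f\in\fq$, and $\fq$ lies in the support.

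Let $E_j$ be the part of weight $j$ of $(\mathcal{I}/\mathcal{I}^2)\otimes_zk[[t]]$. It vanishes unless $j=\pm1,\pm2$. Each cohomology class of $\fg_j$, or of one of our twists of it, has a unique representative vanishing at $\sigma_0$. So, for $i=1,2$ and $N$ in a set of the ultrafilter,
\[
\operatorname{Hom}(E_j,k[t]/t^i)=\Sel\bigl(F,\fg_j\otimes(\chi_N^j\bmod t^i)\bigr).
\]
The rank of $E_j$ is at most the dimension of the image of $\operatorname{Hom}(E_j,k[t]/t^2)$ in $\operatorname{Hom}(E_j,k)$. Proposition~\ref{prop:selmer} and the graded Nakayama lemma finish the proof.
\end{proof}

\subsection{Proof of the main result}

Let $x_i$ be the generators in Proposition~\ref{prop:patched}(c). By Nakayama's lemma, $J_\fq$ is generated by the monomials of weight zero in the $x_i$.

If $I$ is one-sided there are no such monomials, so $J_\fq=0$. A component of the support of $M_\infty$ through $\fq$ then lies in $\operatorname{Spec}R^{(0)}/J$. As $D>1$, this contradicts parts (a) and (b) of Proposition~\ref{prop:patched}.

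So $I$ is balanced. By~\eqref{eq:sums} there are exactly $D$ generators, and since $d\geq2$ their weights satisfy (A1).

\subsubsection{The local ring at a reducible point}

The ring of weight zero polynomials in the $x_i$ has dimension $D-1$ over $k$. A homogeneous system of parameters for it gives $D-1$ elements that generate $J_\fq$ up to radical. Choose $\fp\subset\fq$ minimal among the primes of the support of $M_\infty$ that contain $J$. By Krull's theorem it has codimension at most $D-1$ in that support.

By Proposition~\ref{prop:patched}(a) and (b), the codimension is exactly $D-1$, and $(R^{(0)}/J)_\fp$ is a field of characteristic zero. Complete at $\fp$, choose a coefficient field, and extend scalars to its algebraic closure $\kappa$. The ring $B$ of Section~\ref{sect:spin} surjects onto the resulting graded ring. In weight zero this is an isomorphism, because $A$ is a domain of dimension $D-1$. Every nonzero homogeneous ideal of $B$ meets $A$ nontrivially, so it is an isomorphism in all weights.

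Thus $M_\infty$ gives a nonzero maximal Cohen--Macaulay $A$-module $M$ satisfying~\eqref{eq:spin}. We check the remaining hypotheses of Theorem~\ref{thm:window}.

Each $\ad^0\rho_\tau$ is irreducible on $\Gamma$, because its reduction is, by (i). Suppose a combination of the cocycles $c_i$ of weight $j$ attached to $r$ is a coboundary on $\Gamma_F$. It vanishes at $\sigma_0$, so it is zero. Since the entries of $r$ generate $R$, the combination is trivial. Independence persists under conjugation by $\tau$, and under restriction to the finite index subgroup $\Gamma$. This proves (A2).

For $v\in Q_N$, a generator $\gamma_v$ of tame inertia has eigenvalues $1$ and $y_{v,i}^{\pm1}$, where the $y_{v,i}$ are the generators of $\Z_p^{nm}\subset S_\infty^\times$. Choose a prime above $\fp$ in the algebra generated by $R^{(0)}$ and $S_\infty$ on $M_\infty$. Its contraction to $S_\infty$ has height $D-1$.

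Suppose each of the $D$ families $(v_\tau)$ had a multiplicative relation among its $y_{v_\tau,i}$ modulo this prime. The prime would then contain $D$ series in disjoint sets of variables, each nonzero modulo $\varpi$. These form a regular sequence, which is impossible. So some family has no relation. For that family put
\[
\gamma_0=\prod_\tau\tau^{-1}\gamma_{v_\tau}\tau\in\Gamma.
\]
No other conjugate of $v_\tau$ lies in $Q_N$, so $r_\tau(\gamma_0)=r(\gamma_{v_\tau})$. This proves (A3).

If $n$ is odd, Theorem~\ref{thm:window} gives $M=0$, a contradiction.

\subsubsection{Half-spin representations}

For even $n$, the contradiction comes from the following lemma.

\begin{lem}
If $n$ is even, $H=M\otimes_A\Omega$ has a wide constituent.
\end{lem}
\begin{proof}
Put
\[
f_\pm(q)=\frac12\Bigl(\prod_{i=1}^n(1+q^i)\pm\prod_{i=1}^n(1-q^i)\Bigr).
\]
Let $\mathcal{P}$ be the span of $(f_++f_-)^d$ and $(f_+-f_-)^d$.

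The discrete series of $\Sp_{2n}(\mathbb{R})^d$ with trivial infinitesimal character are indexed by tuples $(I_\tau)$ of subsets of $\{1,\dots,n\}$, which record the signs of the Harish-Chandra parameter. Each contributes one line to cohomology, of Hodge degree $\sum e(I_\tau)$.

Fix the finite part of $\pi$, and apply Arthur's multiplicity formula~\cite[Theorem 1.5.2]{Ar}. For a parameter $\Pi_{2n+1}$, all tuples occur once. For a parameter $\Pi_{2n}\boxplus1$, the character of $\pi_\infty$ on the nontrivial element of the component group is a constant times $(-1)^{\sum|I_\tau|}$. So exactly the tuples of one total parity occur. In either case the Hodge polynomial lies in $\mathcal{P}$. The same is then true of every joint eigenspace of $\mathbb{T}_N$ and $\Delta_N$ in $M_N\otimes\qpbar$.

On a fixed open subgroup of inertia at a place above $p$, each $r_{\pi,\tau}(\gamma)$ has eigenvalues $\epsilon(\gamma)^i$ for $|i|\leq n$. By Lemma~\ref{lem:relation}, $\gamma^2$ acts on $M_N$ with eigenvalues among the $\epsilon(\gamma)^{d\delta-2j}$. By Sen's theorem and the Hodge--Tate comparison, when $\epsilon(\gamma)\neq1$ their multiplicities on each joint eigenspace are its Hodge numbers.

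Fix such a $\gamma$, and replace it by a power so that it lies in $\cG$. The projectors $e_j$ onto the generalized eigenspaces of $\gamma^2$ are polynomials in $\gamma^2$ over $\Q_p$, independent of $N$. For every rational linear form $(c_j)$ vanishing on $\mathcal{P}$ we have
\[
\sum_jc_j\operatorname{tr}_{\cO[\Delta_N][1/p]}\bigl(Te_j\mid M_N[1/p]\bigr)=0\qquad(T\in\mathbb{T}_N).
\]
These identities pass to $M_\infty$, with traces over $S_\infty[1/p]$. Over the fraction field of $S_\infty$ we may take for $T$ the idempotent of the unique component of the support through $\fp$. It follows that $\sum_j\dim(e_jH)q^j\in\mathcal{P}$.

The matrices $\rho_\tau(\gamma)$ all have the same eigenvalues, prescribed by $I$. So the corresponding polynomials for $S^+$ and $S^-$ are $f_+$ and $f_-$, in an order that does not depend on $\tau$. The products $f_+^{d-i}f_-^i$ are linearly independent. In a nonzero element of $\mathcal{P}$, they occur for all even $i$ or for all odd $i$ in $[0,d]$. Hence one of $i=0,1$ occurs, and so does one of $i=d-1,d$. In either order, some constituent of $H$ involves $S^-$ at most once.
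\end{proof}

This contradicts Theorem~\ref{thm:window}. In every case the assumption that $\rho_0|_{G_F}$ is not modular has failed, and Theorem~\ref{thm:main} is proved.\qed

\end{document}
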